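\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\qandq}{\quad\text{and}\quad}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{\textbf{Remark}}
\newtheorem*{notation}{\textbf{Notation}}

\title{Bundle switching for Anosov actions of semisimple groups}
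\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n \ge 3$, the group $\SL(2n,\bbR) \times \SL(n,\bbR)$ has a minimal real-analytic Anosov action on a closed manifold which preserves no probability measure. Anosov actions of higher rank semisimple Lie groups are therefore not always algebraic. In contrast, an action of a higher rank semisimple group with a dense set of Anosov elements always preserves a smooth volume. This removes the volume assumption from the classification of totally Anosov actions.
\end{abstract}

\maketitle

\section{Introduction}

A guiding principle of the Zimmer program is that a sufficiently hyperbolic action of a higher rank semisimple Lie group, or of a lattice in such a group, should be of algebraic origin. For lattices, Hurder conjectured that one Anosov element is enough \cite{Hur}. See \cite{BRHW} for actions on nilmanifolds and \cite{LM} for recent work in the volume preserving case. This paper answers the corresponding question for connected groups.

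Let $G$ be a connected semisimple Lie group with finite center. We say $G$ has \emph{higher rank} if each of its simple factors has real rank at least two. Let $\fa$ be a maximal $\bbR$-split Cartan subalgebra, let $A = \exp \fa$, and let $C$ be the identity component of the centralizer of $A$. Then $C$ is the product of $A$ and a compact group.

Suppose $G$ acts smoothly and locally freely on a closed connected manifold $X$, and let $E^c$ be the bundle tangent to the orbits of $C$. An element $a \in \fa$ is \emph{Anosov} if $e^a = \exp a$ preserves a continuous splitting
\[
    TX = E^s_a \oplus E^c \oplus E^u_a
\]
where $E^s_a$ is uniformly contracted and $E^u_a$ is uniformly expanded. The action is \emph{Anosov} if it has an Anosov element, and \emph{totally Anosov} if such elements are dense in $\fa$.

An action is \emph{algebraic}, or bi-homogeneous, if it is given by left translations on a space $K \backslash H / \Gamma$. Here $H$ is a Lie group, $G$ acts through a homomorphism to $H$, $\Gamma$ is a cocompact lattice, and $K$ is a compact subgroup commuting with the image of $G$. Every algebraic action preserves the probability measure induced by Haar measure.

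Goetze and Spatzier classified volume preserving Anosov actions under restrictions on the rank and on the Lyapunov spaces \cite{GS}. Spatzier and Vinhage classified totally Anosov actions with one-dimensional coarse Lyapunov spaces under a strong transitivity assumption \cite{SV}. The most general result is due to Damjanovi\'c, Spatzier, Vinhage, and Xu.

\begin{thm}[\cite{DSVX}] \label{thm:dsvx}
Suppose $G$ has higher rank. A $C^\infty$ totally Anosov action of $G$ which preserves a smooth volume is, up to a finite cover, $C^\infty$ conjugate to an algebraic action.
\end{thm}

To our knowledge, it has been open whether either of the two hypotheses, the invariant volume and the density of Anosov elements, can be dropped, and whether every Anosov action of a higher rank group is algebraic. We show that the last question has a negative answer.

\begin{thm} \label{thm:example}
For each $n \ge 3$, there is a locally free real-analytic action of $G = \SL(2n,\bbR) \times \SL(n,\bbR)$ on a closed connected manifold of dimension $6n^2-2$ such that
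\begin{enumerate}
    \item the action is Anosov, with real-analytic stable and unstable bundles,
    \item every orbit of the factor $\SL(2n,\bbR)$ is dense,
    \item there is no invariant Borel probability measure, and
    \item the action is not totally Anosov.
\end{enumerate}
\end{thm}

By item (3), neither the action nor any finite cover of it is topologically conjugate to an algebraic action. Item (4) is unavoidable, as the next result shows.

\begin{thm} \label{thm:volume}
If $G$ has higher rank, then every $C^\infty$ totally Anosov action of $G$ preserves a smooth volume.
\end{thm}

Combining this with Theorem \ref{thm:dsvx} gives a classification with no assumption of an invariant measure or of transitivity.

\begin{cor} \label{cor:classify}
If $G$ has higher rank, then every $C^\infty$ totally Anosov action of $G$ is, up to a finite cover, $C^\infty$ conjugate to an algebraic action.
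\end{cor}

Thus the volume hypothesis in Theorem \ref{thm:dsvx} is redundant, and the corollary becomes false if ``totally Anosov'' is weakened to ``Anosov.''

\medskip

The example is built by bundle switching. This technique was introduced by Rodriguez Hertz, Rodriguez Hertz, and Ures \cite{RHRHU} and was developed in higher dimensions by Hammerlindl \cite{Ham}. One takes a system on $S^1 \times N$ with an attracting copy of $N$ and a repelling copy of $N$, and shears along a vector field on $N$ in the region between them. The direction of the shear and the direction of the circle then trade roles as one passes from one copy to the other. In those papers, a stable direction is traded for a center direction.

Here we trade a stable direction for an unstable one. This is possible because the orbit direction is neutral, so the dynamics on $N$ can run forwards on the attractor and backwards on the repeller. To obtain an action of a higher rank group, we replace the circle by a Grassmannian and make one switch along each circle joining two neighbouring coordinate planes. Some directions in $N$ cannot take part in any switch. The second factor of $G$ is there to keep them hyperbolic.

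Theorem \ref{thm:volume} comes from examining a switch in an arbitrary action. When Anosov elements are dense, the exponents at its two ends must agree. This forces the exponents of every $A$-invariant measure to sum to zero.

\medskip

Several of the ingredients are known. The switches fit together into an action induced from a parabolic subgroup. Induction is the standard source of actions without invariant measures, and it is studied by Stuck \cite{Stu} and by Nevo and Zimmer \cite{NZ}. The new point is that the fiber can be chosen so that the induced action is Anosov. A single switch is the foliated geodesic flow of a foliation by hyperbolic surfaces; compare \cite{BGM}. Our fiber is a variant of the twisted Weyl chamber flows in \cite{KS}, and comparing points along a root subgroup by using the kernel of the root is a familiar device from the same paper. The passage from vanishing Jacobians to a smooth volume follows standard lines. See \cite{DX} for a volume theorem for totally nonsymplectic abelian actions.

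In related work, Franks and Williams constructed Anosov flows with an attractor and a repeller \cite{FW}. For the group $\bbR^2$, Vinhage obtained Anosov actions which are neither algebraic nor totally Anosov by a time change of a product of flows \cite{Vin}. In the opposite direction to Theorem \ref{thm:example}, Arosemena Serrato has shown that locally free codimension one actions of simple higher rank groups have invariant measures \cite{Aro}.

Our construction needs both factors of $G$, and we leave the following open.

\begin{question}
Is every Anosov action of a simple Lie group of real rank at least two algebraic?
\end{question}

Section \ref{sec:circle} describes one switch in isolation. Section \ref{sec:construction} constructs the action in Theorem \ref{thm:example}, using a lattice which is produced in Section \ref{sec:lattice}. Section \ref{sec:totally} studies the exponents of a totally Anosov action, and Section \ref{sec:volume} uses them to prove Theorem \ref{thm:volume}. Only Corollary \ref{cor:classify} depends on Theorem \ref{thm:dsvx}.

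\section{A switch on the circle} \label{sec:circle}

\begin{notation}
If a Lie group acts on a manifold and $\zeta$ is in its Lie algebra, then $\hat\zeta$ denotes the vector field generating the action of $\exp(t\zeta)$. Each group element $g$ satisfies
\begin{equation} \label{eq:ad}
    g_* \hat\zeta = \widehat{\Ad_g \zeta}.
\end{equation}
If $P$ is a closed subgroup of a Lie group $L$ and $P$ acts on $N$, then $L \times_P N$ is the quotient of $L \times N$ by the relation $(gp,x) \sim (g,px)$. We write $[g,x]$ for the class of $(g,x)$. This space is a bundle over $L/P$ with fiber $N$, and $L$ acts on it by $g'[g,x] = [g'g,x]$.
\end{notation}

Let $B \subset \SL(2,\bbR)$ be the group of upper triangular matrices with positive diagonal, and suppose that $B$ acts locally freely on a closed manifold $N$. Set
\[
    \xi = \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix},
    \quad
    \eta = \begin{pmatrix} 0 & 1 \\ 0 & 0 \end{pmatrix},
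    \qandq
    \kappa = \begin{pmatrix} 0 & -1 \\ 1 & 0 \end{pmatrix}.
\]
On $N$, the flow of $\hat\xi$ expands the vector field $\hat\eta$. On $S^1 \times N$, with angle coordinate $\theta$, define
\begin{align*}
    Z &= \cos 2\theta \; \hat\xi - \sin 2\theta \, (\partial_\theta + 2\hat\eta), \\
    Z^+ &= \sin\theta \cos\theta \; \hat\xi - \sin^2\theta \; \partial_\theta + \cos 2\theta \; \hat\eta, \\
    Z^- &= \sin\theta \cos\theta \; \hat\xi + \cos^2\theta \; \partial_\theta + \cos 2\theta \; \hat\eta.
\end{align*}
The flow of $Z$ has an attractor $\{0\} \times N$ on which $Z = \hat\xi$ and a repeller $\{\pi/2\} \times N$ on which $Z = -\hat\xi$. Between them it shears along $\hat\eta$.

\begin{lemma} \label{lemma:switch}
The fields $Z$, $Z^+$, and $Z^-$ are linearly independent at every point, and the time $t$ map of $Z$ sends $Z^\pm$ to $e^{\pm 2t} Z^\pm$.
\end{lemma}

\begin{proof}
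Let $k_\theta = \exp(\theta\kappa)$. The map $(\theta,x) \mapsto [k_\theta,x]$ identifies $S^1 \times N$ with $\SL(2,\bbR) \times_B N$, on which $\SL(2,\bbR)$ acts locally freely. Given $\zeta \in \mathfrak{sl}(2,\bbR)$, write $k_\theta^{-1} \zeta k_\theta = c\kappa + \beta$ with $\beta$ upper triangular. The vector field of $\zeta$ at $(\theta,x)$ is then $c\,\partial_\theta + \hat\beta$. For $\zeta = \xi$, $\eta$, and $\eta^T$, this gives $Z$, $Z^+$, and $Z^-$. Now apply \eqref{eq:ad}.
\end{proof}

On the attractor, $\hat\eta = Z^+$ is unstable and the stable field $Z^-$ is transverse to $N$. On the repeller, $\hat\eta = -Z^-$ is stable and the unstable field $Z^+$ is transverse to $N$. This is the switch.

The lemma says nothing about the directions in $N$ transverse to the orbits of $B$. If $B$ preserves a volume on $N$, then the flow contracts volume in these directions on the attractor and expands it on the repeller. In the next section we overpower this behaviour with a flow that commutes with $B$.

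\section{Construction} \label{sec:construction}

Fix $n \ge 3$. Write $G_1 = \SL(2n,\bbR)$, $G_2 = \SL(n,\bbR)$, and $G = G_1 \times G_2$. Let $M_n$ be the space of real $n \times n$ matrices, and let $P \subset G_1$ be the group of all matrices
\begin{equation} \label{eq:p}
    p = \begin{pmatrix} I & w \\ 0 & I \end{pmatrix}
        \begin{pmatrix} e^t g & 0 \\ 0 & e^{-t} h \end{pmatrix},
    \qquad g,h \in \SL(n,\bbR), \quad t \in \bbR, \quad w \in M_n.
\end{equation}
Then $G_1/P$ is the Grassmannian of oriented $n$-planes in $\bbR^{2n}$. Define a representation $\rho$ of $P \times G_2$ on $V = M_n$ by
\[
    \rho(p,g')\, v = e^{-2t} g' v h^{-1},
\]
and form the semidirect product $H = (P \times G_2) \ltimes_\rho V$. We regard $P$ and $G_2$ as commuting subgroups of $H$.

\begin{prop} \label{prop:lattice}
There is a cocompact lattice $\Gamma \subset H$ such that every orbit of $P$ in $H/\Gamma$ is dense.
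\end{prop}

We prove this in the next section. Define
\[
    N = H/\Gamma \qandq X = G_1 \times_P N.
\]
These are closed connected real-analytic manifolds, of dimensions $5n^2-2$ and $6n^2-2$. Since $G_2$ commutes with $P$, the formula
\[
    (g_1,g_2)[g,x] = [g_1 g, g_2 x]
\]
defines a real-analytic action of $G$ on $X$. The stabilizer of $[g,x]$ is conjugate in $G$ to the stabilizer of $x$ in $P \times G_2$. The latter is discrete, so the action is locally free.

The group $G$ is split. We take $\fa$ to consist of the pairs $(a,b)$ of traceless diagonal matrices
\[
    a = \diag(a_1,\ldots,a_{2n}) \qandq b = \diag(b_1,\ldots,b_n),
\]
so that $C = A$. Write $|a| = \max_j |a_j|$.

\begin{lemma} \label{lemma:anosov}
Suppose the entries of $a$ are distinct, the entries of $b$ are distinct, and $|b_i| > 4|a|$ for all $i$. Then $(a,b)$ is an Anosov element, and its stable and unstable bundles are real-analytic.
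\end{lemma}

\begin{proof}
We first split off the directions transverse to the orbits of $G$. The fields $\hat v$ with $v \in V$ span a subbundle of $TN$ complementary to the orbits of $P \times G_2$. For $g \in G_1$ and $x \in N$, let $[g,x,v] \in TX$ be the image of the vector $(0,\hat v(x))$ based at $(g,x) \in G_1 \times N$. By \eqref{eq:ad},
\[
    [gp,x,v] = [g,px,\rho(p)v]
    \qandq
    D(g_1,g_2)[g,x,v] = [g_1 g, g_2 x, \rho(g_2)v].
\]
These vectors therefore form a $G$-invariant real-analytic subbundle $E \subset TX$ complementary to the orbits of $G$.

Let $V_i \subset V$ consist of the matrices supported in row $i$. It is invariant under $\rho(P)$, and $\rho(e^b)$ multiplies it by $e^{b_i}$. Hence $E = E_1 \oplus \cdots \oplus E_n$, where $E_i$ is the $A$-invariant subbundle given by $V_i$.

We have $G_1 = \SO(2n) P$, and the intersection $\SO(2n) \cap P = \SO(n) \times \SO(n)$ preserves the Euclidean norm on $V$. So we may define a norm on $E$ by
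\[
    \| [k,x,v] \| = \|v\| \quad \text{for } k \in \SO(2n).
\]
Given such a $k$, write $e^a k = k'p$ with $k' \in \SO(2n)$ and $p$ as in \eqref{eq:p}. For $v \in V_i$,
\[
    De^{(a,b)} [k,x,v] = [k', \, p e^b x, \, e^{b_i} \rho(p) v].
\]
Both $p$ and $p^{-1}$ have operator norm at most $e^{|a|}$. The same bound then holds for the diagonal blocks $p_1 = e^t g$ and $p_2 = e^{-t} h$ and for their inverses. Since $\det p_1 = e^{nt}$, it follows that $|t| \le |a|$. As $\rho(p)v = e^{-3t} v p_2^{-1}$, every unit vector $\omega \in E_i$ satisfies
\[
    e^{b_i - 4|a|} \le \| De^{(a,b)} \omega \| \le e^{b_i + 4|a|}.
\]
Thus $E_i$ is uniformly contracted if $b_i < 0$ and uniformly expanded if $b_i > 0$.

The bundle tangent to the orbits of $G$ is trivialized by the fields $\hat\zeta$ with $\zeta \in \fg$. No root vanishes on $(a,b)$. So $\fg = \fg^- \oplus \fa \oplus \fg^+$, where $\fg^-$ and $\fg^+$ are the sums of the root spaces whose roots are negative and positive on $(a,b)$. By \eqref{eq:ad}, the element $(a,b)$ is Anosov with
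\[
    E^s = \hat\fg^- \oplus \bigoplus_{b_i < 0} E_i
    \qandq
    E^u = \hat\fg^+ \oplus \bigoplus_{b_i > 0} E_i. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Choose $b$ with distinct non-zero entries, and then choose $a$ small with distinct entries. Lemma \ref{lemma:anosov} gives item (1).

The $G_1$-orbit of $[g,x]$ contains $[g',px]$ for all $g' \in G_1$ and $p \in P$. Hence item (2) follows from Proposition \ref{prop:lattice}.

An invariant probability measure on $X$ would project to a $G_1$-invariant probability measure on the Grassmannian. This has full support, since $G_1$ acts transitively. However, if $a$ has distinct entries, then every orbit of $e^a$ in the Grassmannian converges to one of the finitely many oriented coordinate planes. This contradicts Poincar\'e recurrence and proves item (3).

Item (4) follows from item (3) and Theorem \ref{thm:volume}, whose proof is independent of this section.
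\end{proof}

\begin{remark}
The copy of $\SL(2,\bbR)$ acting on coordinates $n$ and $n+1$ meets $P$ in the group $B$. Its orbit through the base point of the Grassmannian is a circle, and the part of $X$ above this circle is exactly the manifold $S^1 \times N$ of Section \ref{sec:circle}. Applying signed permutations gives a switch between any two coordinate planes that differ in one coordinate.

Above the plane with coordinates $I \subset \{1,\ldots,2n\}$, the exponents of $(a,b)$ on $E_i$ are
\[
    b_i - a_j - \frac{3}{n} \sum_{k \in I} a_k, \qquad j \notin I.
\]
The kernels of these functionals move as $I$ changes. We will see in Lemma \ref{lemma:coarse} that this cannot happen for a totally Anosov action.
\end{remark}

\section{The lattice} \label{sec:lattice}

The idea behind Proposition \ref{prop:lattice} is that $V$ can be made Galois conjugate to the unipotent radical of $P$.

\begin{proof}[Proof of Proposition \ref{prop:lattice}]
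Using \eqref{eq:p}, write $H = S \ltimes (M_n \oplus M_n)$, where $S = \SL(n,\bbR)^3 \times \bbR$ acts by
\begin{equation} \label{eq:saction}
    (g,g',h,t) \cdot (w,v) = \big( e^{2t} g w h^{-1}, \ e^{-2t} g' v h^{-1} \big).
\end{equation}
In these coordinates, $P$ is the subgroup where $g' = I$ and $v = 0$.

Let $D$ be the central division algebra over $\bbQ$ with local invariants $1/n$ at the prime $7$, $-1/n$ at the prime $17$, and zero at all other places \cite[\S 32]{Rei}. It has degree $n$, and $D \otimes \bbR \cong M_n$. Both primes split in $F = \bbQ(\sqrt 2)$. Therefore $D \otimes F$ also has a local invariant of order $n$, and so is a division algebra.

Let $\cO$ be an order in $D$ and set $\Lambda = \cO \otimes \bbZ[\sqrt 2]$. The two real embeddings of $F$ realize $\Lambda$ as a lattice in $M_n \oplus M_n$. Let $\Gamma_1 \subset \Lambda$ and $\Gamma_2 \subset \cO$ be the groups of elements of reduced norm one. Because $D \otimes F$ and $D$ are division algebras, $\Gamma_1$ is a cocompact irreducible lattice in $\SL(n,\bbR)^2$ and $\Gamma_2$ is a cocompact lattice in $\SL(n,\bbR)$. See \cite[Chapters 5 and 6]{Mor}. Irreducibility means that $\Gamma_1$ has dense image in each factor.

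The unit $\epsilon = 3 + 2\sqrt 2$ has Galois conjugate $\epsilon^{-1}$. Put $\tau = \frac12 \log \epsilon$ and
\[
    \Gamma_S = \Gamma_1 \times \Gamma_2 \times \tau\bbZ \subset S.
\]
Under \eqref{eq:saction}, the group $\Gamma_1$ acts on $\Lambda$ by left multiplication, $\Gamma_2$ acts by right multiplication, and $\tau$ acts by multiplication by $\epsilon$. So $\Gamma_S$ preserves $\Lambda$, and $\Gamma = \Gamma_S \ltimes \Lambda$ is a cocompact lattice in $H$.

It remains to show that the orbits of $P$ are dense. The manifold $H/\Gamma$ fibers over $S/\Gamma_S$, and the fibers are the tori $(M_n \oplus M_n)/s\Lambda$ with $s \in S$. The line $\bbR \oplus 0$ is dense in $\bbR^2/\bbZ[\sqrt 2]$. Tensoring with $\cO$ shows that $M_n \oplus 0$ is dense in $(M_n \oplus M_n)/\Lambda$. As $S$ preserves $M_n \oplus 0$, the same holds in every fiber. Hence a closed $P$-invariant set is a union of fibers.

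The image of $P$ in $S$ is the normal subgroup $\{g' = I\}$. Its orbits in $S/\Gamma_S$ are all dense, since $\Gamma_1$ has dense image in the factor $g'$. Thus a non-empty closed $P$-invariant set is all of $H/\Gamma$.
\end{proof}

\section{Totally Anosov actions} \label{sec:totally}

For the rest of the paper, $G$ is any higher rank group with a $C^\infty$ totally Anosov action on $X$. Let $W$ be the Weyl group, and give $\fa^*$ a $W$-invariant inner product. For a restricted root $\alpha$, write $\fg_\alpha$ for its root space and $s_\alpha \in W$ for its reflection.

By \eqref{eq:ad}, the group $A$ preserves a continuous metric on $E^c$. So for an Anosov element $a$,
\begin{equation} \label{eq:decay}
    E^s_a = \{ v \in TX : \|De^{ta} v\| \to 0 \text{ as } t \to +\infty \}
    \qandq
    E^u_a = E^s_{-a}.
\end{equation}

\begin{lemma} \label{lemma:preserve}
Let $a$ be an Anosov element.
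\begin{enumerate}
    \item The group $C$ preserves $E^s_a$ and $E^u_a$.
    \item If $\alpha(a) < 0$, then every $u \in \exp \fg_\alpha$ preserves $E^s_a$.
    \item If $\sigma \in G$ normalizes $A$ and represents $w \in W$, then $wa$ is Anosov and $D\sigma(E^s_a) = E^s_{wa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e^{ta} g e^{-ta}$ stays in a compact subset of $G$ for $t \ge 0$, then \eqref{eq:decay} shows that $g$ preserves $E^s_a$. This gives (1) and (2). For (3), note that $\sigma$ conjugates $e^a$ to $e^{wa}$ and normalizes $C$.
\end{proof}

Let $E'$ be a continuous $A$-invariant subbundle and let $\mu$ be an $A$-invariant probability measure. Define
\[
    J(E',\mu)(b) = \int \log \big| \det De^b|_{E'} \big| \, d\mu, \qquad b \in \fa.
\]
By the chain rule, this is linear in $b$ and does not depend on the choice of continuous metric on $E'$.

The next lemma is the usual coarse Lyapunov decomposition. We include a proof because we do not assume transitivity.

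\begin{lemma} \label{lemma:coarse}
There are a finite set $\Delta \subset \fa^*$ of unit vectors and a continuous $A$-invariant splitting
\[
    TX = E^c \oplus \bigoplus_{\chi \in \Delta} E^\chi
\]
such that
\begin{enumerate}
    \item no $\chi \in \Delta$ vanishes at an Anosov element $a$, and $E^s_a = \bigoplus_{\chi(a) < 0} E^\chi$, and
    \item for each $A$-invariant probability measure $\mu$, there are constants $c_\chi(\mu) > 0$ such that $J(E^\chi,\mu) = c_\chi(\mu) \chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ and $a'$ be Anosov. The projections defined by the splitting of $a$ are continuous and commute with $De^{ta'}$. By \eqref{eq:decay}, they preserve $E^s_{a'}$ and $E^u_{a'}$. Hence the projections for $a$ and $a'$ commute. A product of commuting continuous projections is a continuous projection, and it has constant rank since $X$ is connected.

Any finitely many Anosov splittings therefore have a common refinement into continuous $A$-invariant subbundles. The number of summands is bounded by $\dim X$, so one such refinement
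\[
    TX = E^c \oplus E_1 \oplus \cdots \oplus E_r
\]
works for all Anosov elements at once. That is, each $E_i$ lies in $E^s_a$ or in $E^u_a$ for every Anosov $a$, and any two of the $E_i$ are separated by some Anosov element.

The number $J(E_i,\mu)(a)$ is negative if $E_i \subset E^s_a$ and positive if $E_i \subset E^u_a$. So the sign of $J(E_i,\mu)$ on a dense subset of $\fa$ is non-zero and independent of $\mu$. It follows that these functionals are all positive multiples of one unit vector $\chi_i$. The $\chi_i$ are distinct, and we set $E^{\chi_i} = E_i$.
\end{proof}

Suppose $\sigma$ represents $w \in W$. By item (3) of Lemma \ref{lemma:preserve}, $w$ permutes $\Delta$ and $D\sigma(E^\chi) = E^{w\chi}$. The measure $\sigma_*\mu$ is again $A$-invariant, and conjugating by $\sigma$ gives
\begin{equation} \label{eq:weyl}
    c_{w\chi}(\sigma_*\mu) = c_\chi(\mu).
\end{equation}

For a root $\alpha$, choose $\zeta \in \fg_\alpha$ and $\zeta' \in \fg_{-\alpha}$ forming an $\mathfrak{sl}_2$-triple with the coroot. Then
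\[
    \sigma_\alpha = \exp(\zeta) \exp(-\zeta') \exp(\zeta)
\]
represents $s_\alpha$. In Section \ref{sec:circle}, this element exchanges the attractors and the repellers. So we may think of $\mu$ and $(\sigma_\alpha)_*\mu$ as the two ends of a switch.

\begin{lemma} \label{lemma:ends}
If $\chi \in \Delta$ is not proportional to $\alpha$, then $c_\chi((\sigma_\alpha)_*\mu) = c_\chi(\mu)$.
\end{lemma}

\begin{proof}
Choose $b \in \ker\alpha$ with $\chi(b) \ne 0$, and set
\[
    \phi_t(x) = \log \big| \det De^{tb}|_{E^\chi(x)} \big|.
\]
We claim that for each $u \in \exp \fg_\alpha$, the difference $\phi_t(ux) - \phi_t(x)$ is bounded independently of $t$ and $x$.

Since $\chi$ is not proportional to $\alpha$, there is $a_0 \in \ker\chi$ such that $\alpha(a_0) < 0$ and $\chi'(a_0) \ne 0$ for every $\chi' \in \Delta$ other than $\pm\chi$. Choose Anosov elements $a$ and $a'$ close to $a_0$ with $\chi(a) < 0 < \chi(a')$. By Lemma \ref{lemma:coarse},
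\[
    E^s_a = E^\chi \oplus (E^s_a \cap E^s_{a'}).
\]
Both $\alpha(a)$ and $\alpha(a')$ are negative, so $u$ preserves $E^s_a$ and $E^s_{a'}$. Hence $u$ acts on the quotient bundle $E^s_a/(E^s_a \cap E^s_{a'})$, which is $A$-equivariantly isomorphic to $E^\chi$. Let $\delta(x)$ be the logarithm of the absolute value of its determinant at $x$. As $u$ commutes with $e^{tb}$,
\[
    \phi_t(ux) + \delta(x) = \delta(e^{tb}x) + \phi_t(x).
\]
The function $\delta$ is continuous, and the claim follows.

The claim applies equally to the root $-\alpha$. Using it three times shows that $\phi_t \circ \sigma_\alpha - \phi_t$ is bounded independently of $t$. Its integral with respect to $\mu$ is
\[
    t \, \big( c_\chi((\sigma_\alpha)_*\mu) - c_\chi(\mu) \big) \, \chi(b).
\]
Letting $t \to \infty$ proves the lemma.
\end{proof}

\begin{prop} \label{prop:zero}
For every $A$-invariant probability measure $\mu$,
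\[
    \sum_{\chi \in \Delta} J(E^\chi,\mu) = 0.
\]
\end{prop}

\begin{proof}
Write $c_\chi = c_\chi(\mu)$. By \eqref{eq:weyl} and Lemma \ref{lemma:ends},
\begin{equation} \label{eq:reflect}
    c_{s_\alpha \chi} = c_\chi \quad \text{whenever } \chi \notin \bbR\alpha.
\end{equation}
We show that the same equality holds when $\chi \in \bbR\alpha$. This is where we use that every simple factor has rank at least two.

The irreducible component of the root system containing $\alpha$ has a root $\beta$ which is neither proportional nor orthogonal to $\alpha$. Put $\beta' = s_\alpha \beta$, so that $s_\alpha = s_{\beta'} s_\alpha s_\beta$. For $\chi \in \bbR\alpha$, we have
\[
    \chi \notin \bbR\beta, \qquad
    s_\beta \chi \notin \bbR\alpha, \qquad \text{and} \qquad
    s_\alpha s_\beta \chi \notin \bbR\beta'.
\]
The last of these holds because applying $s_\beta s_\alpha$ turns it into the first. Three uses of \eqref{eq:reflect} now give $c_{s_\alpha\chi} = c_\chi$.

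Thus $\chi \mapsto c_\chi$ is $W$-invariant. The functional $\sum c_\chi \chi$ is then fixed by $W$, and so it is zero.
\end{proof}

\section{An invariant volume} \label{sec:volume}

Fix an Anosov element $a$ and write $f = e^a$. This is a $C^\infty$ partially hyperbolic diffeomorphism whose center exponents vanish for every invariant measure. Its Pesin stable and unstable manifolds are therefore the leaves of the foliations $W^s$ and $W^u$ tangent to $E^s_a$ and $E^u_a$.

An $f$-invariant probability measure is a \emph{$u$-Gibbs state} if its conditional measures on plaques of $W^u$ are absolutely continuous. We use the following standard results.
\begin{enumerate}
    \item[(a)] The $u$-Gibbs states form a non-empty compact convex set. In a foliation box, their conditional densities are given by a positive continuous function. See \cite{PeS} and \cite[\S 11.2]{BDV}.
    \item[(b)] An invariant measure is a $u$-Gibbs state if and only if its entropy equals the integral of the sum of its positive Lyapunov exponents \cite{LS,LY}.
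    \item[(c)] The holonomies of $W^s$ and $W^u$ between smooth transversals are absolutely continuous, with positive continuous Jacobians \cite{PuS}.
    \item[(d)] A function which is uniformly $C^\infty$ along the leaves of two complementary transverse continuous foliations with uniformly $C^\infty$ leaves is itself $C^\infty$ \cite{Jou}.
\end{enumerate}

\begin{lemma} \label{lemma:both}
There is a $C$-invariant probability measure $\mu$ which is a $u$-Gibbs state for both $f$ and $f^{-1}$.
\end{lemma}

\begin{proof}
The group $C$ commutes with $f$ and maps unstable leaves diffeomorphically to unstable leaves. So it acts continuously and affinely on the set of $u$-Gibbs states of $f$. Since $C$ is amenable, (a) gives a fixed point $\mu$. By (b) and Proposition \ref{prop:zero},
\[
    h_\mu(f^{-1}) = h_\mu(f)
    = \sum_{\chi(a) > 0} J(E^\chi,\mu)(a)
    = \sum_{\chi(a) < 0} J(E^\chi,\mu)(-a).
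\]
The right hand side is the integral of the sum of the positive exponents of $f^{-1}$. Applying (b) to $f^{-1}$ completes the proof.
\end{proof}

\begin{lemma} \label{lemma:smooth}
The measure $\mu$ has a positive $C^\infty$ density.
\end{lemma}

\begin{proof}
Near any point, identify $X$ with $C_0 \times T$, where $C_0$ is a neighbourhood of the identity in $C$ and $T$ is a small smooth disc transverse to the orbits of $C$. Since $\mu$ is $C$-invariant, it is locally the product of Haar measure and a measure $\nu$ on $T$.

The group $C$ permutes the leaves of $W^u$ and of $W^s$. These foliations therefore project along its orbits to complementary transverse foliations $\cF^u$ and $\cF^s$ of $T$, with uniformly smooth leaves. A holonomy of $\cF^u$ between two plaques of $\cF^s$ is the quotient by $C$ of a holonomy of $W^u$. So it has a positive continuous Jacobian by (c), and the same holds with $s$ and $u$ exchanged. The conditional measures of $\nu$ on the plaques of $\cF^u$ and $\cF^s$ are the projections of those of $\mu$.

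Shrinking $T$, take product coordinates $(p,q)$ in which the plaques of $\cF^u$ and $\cF^s$ are the sets where $q$ and $p$, respectively, are constant. Let $dp$ and $dq$ be the leaf volumes on the two axes. Absolute continuity shows that Lebesgue measure on $T$ is a positive continuous multiple of $dp\,dq$. Together with (a) and Lemma \ref{lemma:both}, it also gives
\[
    \nu = r_1(p,q) \, dp \, d\nu_1(q) = r_2(p,q) \, d\nu_2(p) \, dq
\]
for some measures $\nu_1, \nu_2$ and positive continuous functions $r_1, r_2$. Projecting to the $q$-axis,
\[
    \Big( \int r_1(p,q) \, dp \Big) \, d\nu_1(q)
    = \Big( \int r_2(p,q) \, d\nu_2(p) \Big) \, dq.
\]
Hence $\nu$ is either zero or has a positive continuous density. As $X$ is connected, the second alternative holds everywhere.

Fix a smooth volume $m$ and write $\mu = e^\psi m$ with $\psi$ continuous. Invariance of $\mu$ gives
\begin{equation} \label{eq:cohom}
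    \psi(x) = \psi(gx) + \log \Jac(g,x) \qquad \text{for all } g \in C,
\end{equation}
where the Jacobian is taken with respect to $m$. Iterating this with $g = f$ shows that, for $y \in W^s(x)$,
\[
    \psi(y) - \psi(x) = \sum_{j \ge 0} \big( \log \Jac(f,f^j y) - \log \Jac(f,f^j x) \big).
\]
The derivatives of $f^j$ along stable leaves, of each fixed order, decay exponentially. So $\psi$ is uniformly $C^\infty$ along $W^s$; compare \cite{LMM}. The same holds along $W^u$. By \eqref{eq:cohom}, the restriction $\psi|_T$ is then uniformly $C^\infty$ along $\cF^s$ and $\cF^u$. It is $C^\infty$ by (d), and \eqref{eq:cohom} shows that $\psi$ is $C^\infty$ on $C_0 \times T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Lemmas \ref{lemma:both} and \ref{lemma:smooth} give a smooth $A$-invariant volume $\mu$. Let $u \in \exp\fg_\alpha$, and choose $b \in \fa$ with $\alpha(b) < 0$. With respect to $\mu$, the Jacobian of $u$ at $x$ equals the Jacobian of $e^{tb} u e^{-tb}$ at $e^{tb}x$. As $t \to +\infty$, these group elements tend to the identity, so their Jacobians tend uniformly to one. Hence $u$ preserves $\mu$.

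Since $G$ is connected and has no compact factors, it is generated by the sets $\exp\fg_\alpha$. Thus $\mu$ is $G$-invariant.
\end{proof}

\end{document}
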